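\documentclass[11pt,a4paper]{article}
\usepackage[]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}

\begin{document}

\begin{center}
\Large \bf A local-to-global principle for convexity in high dimension
and a convexity test of polynomial size.
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Tests for the convexity of a set $S\subset\R^d$ have been based on maximal
spacings, on $U$-statistics and on learning algorithms. The number of
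observations they need grows faster than any power of $d$. Even when one may
choose the points at which membership in $S$ is observed, the best bound known
under the Gaussian measure is exponential in $\sqrt d$, whereas the lower bounds
of Chen, De, Nadimpalli, Servedio and Waingarten (2025) are powers of $d$.

We prove that a function whose Hessian is positive semidefinite outside a set of
small measure is close to a convex function. This holds for every log-concave
measure $\mu$, with a loss that is only linear in the dimension. As an
application, we construct a convexity test that observes membership at a number
of points polynomial in $d$ and $1/\eps$. It never rejects a convex set, and it
rejects with high probability every Borel set at $\mu$-distance at least $\eps$
from all convex sets.
\end{abstract}

\noindent{\it Key words}: convexity test, curse of dimensionality, log-concave
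measure, optimal transport, property testing.

\section{Introduction}

Convexity is the most familiar shape restriction in set estimation, and several
procedures have been devised to check it from data. A decision rule built on the
midpoints of pairs of observations is given in \cite{dhl}. In \cite{acf}, the
theory of maximal spacings of \cite{deh,jan} is extended to non-uniform
densities, and convexity is rejected when the convex hull of the sample contains
too large an empty ball. These procedures are consistent in each fixed dimension.
However, the gaps that a spacing statistic can detect have radius at least of
order $(\log n/n)^{1/d}$, so the sample size has to be exponential in $d$. This
raises the question of whether convexity can be tested at all in high dimension.

The question has been studied in the theory of property testing. One fixes a
reference probability $\mu$, for instance the standard Gaussian law or the
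uniform law on a box. At each design point one observes whether or not it belongs
to $S$, as in the sampling model of \cite{cfr}. The alternative hypothesis is that
$\mu(S\triangle C)\geq\eps$ for every convex set $C$. The planar case is well
understood \cite{ras,bmr}. For the Gaussian law in $\R^d$ and a small fixed
$\eps$, it is proved in \cite{cfss} that an iid design needs $\exp(c\sqrt d)$
points, and $\exp(cd)$ points if convex sets are never to be rejected. So the
curse of dimensionality cannot be avoided with iid data.

Much less is known when the design points can be chosen. This problem was raised
in \cite{rv}, with the error measured relative to the volume of $S$, and a test
with $(cd/\eps)^d$ observations was given there. Natural tests based on random
segments or on random convex hulls need exponentially many observations
\cite{rv,bb}. For the Gaussian law, the best upper bound we know of is
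$d^{\sqrt d\,\mathrm{poly}(1/\eps)}$. It comes from estimating the whole set
\cite{kos,cfss}, and it does not exploit the freedom of design. On the other hand,
the lower bounds of \cite{cdnsw} are only powers of $d$. Testing the convexity of
Lipschitz functions from Gaussian samples is studied in \cite{fmmn}.

In this paper we show that polynomially many observations suffice, for every
log-concave reference measure and with no regularity assumption on $S$. The main
step is an inequality, stated in Section \ref{sec:main}, which bounds the distance
from a function to the convex functions by the average of the negative part of its
Hessian. It is proved in Appendix A. In Section \ref{sec:test} we use it to
construct tests, first for functions and then for sets (Theorem \ref{th:set}), and
we draw a consequence for the support of a uniform distribution. The proofs for
that section are collected in Appendix B.

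Several of our tools come from earlier work. Removing the violated pairs by means
of a maximal matching is standard in monotonicity testing \cite{fln}. An
inequality of the same type for monotone functions is obtained in \cite{fp} by
optimal transport. Lemma \ref{lem:transport} below is a form of displacement
convexity \cite{mcc} along the generalized geodesics of \cite{ags}. Building a
convex function from membership observations, and then smoothing it at random, is
a technique of convex optimization \cite{lsv}. The new step is Proposition
\ref{prop:step}.

\section{Main definitions and results}\label{sec:main}

The following notation is used in all sections. We write $\|\cdot\|$ for the
Euclidean norm of a vector and the operator norm of a matrix, and $\B(x,r)$ for
the closed ball with centre $x$ and radius $r$. The Lebesgue measure and the
convex hull of a set $S$ are $|S|$ and $\mathcal H(S)$, and $e_1,\dots,e_d$ is
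the canonical basis. The least eigenvalue of a symmetric matrix $A$ is
$\lambda_{\min}(A)$, and $s_+=\max(s,0)$. A probability $\mu$ on $\R^d$ is
\emph{log-concave} if it has a density $\rho$ such that
$$\rho\big((1-s)x+sy\big)\geq\rho(x)^{1-s}\rho(y)^s\quad\text{for all }
x,y\in\R^d,\ 0<s<1.$$
Gaussian laws and uniform laws on convex bodies are examples.

\subsection{The Hessian criterion and its extension}

\begin{definition}
The \emph{concavity} of a $\mathcal C^2$ function $f$ at a point $x$ is
$$\lambda_f(x)=\big(-\lambda_{\min}(\nabla^2f(x))\big)_+.$$
\end{definition}

The classical criterion says that $f$ is convex on an open convex set if and only
if $\lambda_f$ vanishes there. A statistical procedure can only check that
$\lambda_f$ is small at most points. This is a much weaker property in high
dimension, where a set of exponentially small measure can contain the midpoints of
almost all pairs of typical points. Our main inequality shows that it is
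nevertheless enough.

\begin{theorem}\label{th:main}
There is an absolute constant $C_1\geq1$ with the following property. Let
$\Omega\subset\R^d$ be an open convex set of diameter $D<\infty$, and let $\mu$ be
a log-concave probability with $\mu(\Omega)=1$. Let $f\in\mathcal C^2(\Omega)$
and $\Lambda>0$ satisfy $\|\nabla^2f(x)-\nabla^2f(y)\|\leq\Lambda\|x-y\|$ on
$\Omega$. Then for every $t>0$ there is a convex function $g:\R^d\to\R$ such that
\begin{equation}\label{eq:main}
\mu\big\{x\in\Omega:\ f(x)+4t\|x\|^2\neq g(x)\big\}\ \leq\
C_1\,\frac dt\,\log\Big(2+\frac{\Lambda D}{t}\Big)\int(\lambda_f-t)_+\,d\mu .
\end{equation}
\end{theorem}

\begin{remark}
Log-concavity cannot be dropped. If $\mu$ is uniform on three disjoint closed
intervals of the line and $f$ equals $0,1,0$ on them, then the integral in
\eqref{eq:main} vanishes, while the left-hand side is positive for small $t$.
\end{remark}

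The idea of the proof is the following. The function $f+u\|\cdot\|^2/2$ is convex
for large $u$. We decrease $u$ by factors $1-c/d$, and at each step we discard
enough points to destroy all the pairs $(x,y)$ for which the tangent plane at $x$
passes above the graph at $y$. The segments $[x,y]$ have to visit the region where
$\lambda_f>t$. This alone says nothing, since all of them could pass through one
tiny set. We therefore match their endpoints anew by optimal transport, after
which the segments cannot concentrate. The new pairs need not be violations, but
the previous step forces them to be nearly tight, and that is sufficient. The
losses of the successive steps add up instead of multiplying. The details are in
Appendix A.

\section{A test of polynomial size for convexity}\label{sec:test}

\begin{definition}
A randomized test has \emph{one round} if all its design points are drawn before
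anything is observed. It has \emph{two rounds} if a second batch of points may
depend on the observations made at the first. It is \emph{one-sided} if, under the
null hypothesis, it does not reject for any outcome of its random draws.
\end{definition}

It is convenient to normalize the reference measure.

\medskip\noindent\textbf{Condition (N):} $\mu$ is log-concave,
$\int\|x\|^2d\mu\leq100d$, and $\rho(v)\geq e^{-5d}\sup\rho$ for all
$v\in\B(0,1)$.

\medskip
A log-concave density with mean zero and identity covariance satisfies
$\rho(v)\geq2^{-3d-4}\sup\rho$ for $\|v\|\leq1/9$ (see
\cite[Theorem 5.14]{lv}). Hence (N) holds when the mean is zero and the covariance
is $81I$, and this can always be arranged by an affine change of coordinates.
Given $\eps\in(0,1)$ we put
$$R=100\sqrt{d/\eps},\qquad\Omega=\{x:\|x\|<R\},$$
so that $\mu(\Omega^c)\leq\eps/100$ by Markov's inequality.

\subsection{The case of functions}\label{sec:fun}

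Let $\eps,\eta\in(0,1)$ and $L,M\geq1$. Suppose that we can evaluate an unknown
Borel function $p:\R^d\to[0,M]$. Let $Z$ be a random vector with density
$\kappa(z)$ proportional to $\prod_{i=1}^d(1-z_i^2)_+^4$, and let
$\sigma=\eta/(L\sqrt d)$, so that $\|\sigma Z\|\leq\eta/L$. We smooth $p$ and
estimate the Hessian of the result from $n$ independent copies of $Z$:
$$f(x)=\E\,p(x+\sigma Z),\qquad
\hat A(x)=\frac1{n\sigma^2}\sum_{j=1}^np(x+\sigma Z_j)\,
\frac{\nabla^2\kappa(Z_j)}{\kappa(Z_j)}.$$
Let $C_0\geq1$ bound $\int|\partial^\alpha\kappa|$ for $|\alpha|\leq3$ and
$(\int(\partial^\alpha\kappa)^2/\kappa)^{1/2}$ for $|\alpha|=2$. As $\kappa$ is a
product density, $C_0$ can be taken independent of $d$. The remaining parameters
are
\begin{equation}\label{eq:par}
\begin{gathered}
\Lambda=\frac{C_0Md^2}{\sigma^3},\qquad t=\frac{\eta}{4R^2},\qquad
h=\frac t{4\Lambda},\qquad\theta=\frac{th^2}8,\\
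\tau=\frac{\eps t}{10\,C_1d\Lambda\log(2+2R\Lambda/t)},\qquad
T=\Big\lceil\frac6\tau\Big\rceil,\qquad
n=\Big\lceil\frac{10TM}{\theta}\Big\rceil .
\end{gathered}
\end{equation}
All these numbers and their inverses are bounded by a fixed power of
$2dLM/(\eps\eta)$.

\begin{definition}\label{def:trial}
In a \emph{trial} we draw $x$ from $\mu$, and do nothing if $x\notin\Omega$.
Otherwise we draw independent copies $Z_1,\dots,Z_n,Z_1',\dots,Z_n'$ of $Z$,
compute $\hat A(x)$ and a unit eigenvector $e$ for its least eigenvalue, and
consider the events
\begin{itemize}
\item[(E1)] $|p(x+\sigma Z_j)-p(x)|>2\eta$ for some $j$;
\item[(E2)] $p(y_j+he)+p(y_j-he)-2p(y_j)<-2\theta$ for some $j$, where
$y_j=x+\sigma Z_j'$;
\item[(E3)] $\lambda_{\min}(\hat A(x))<-t/2$.
\end{itemize}
We perform $T$ independent trials. \emph{Test A} rejects if (E1) or (E2) occurs in
some trial. \emph{Test B} rejects if (E1) or (E3) occurs in some trial.
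\end{definition}

Test A has two rounds and Test B has one. Each makes at most $5nT$ evaluations.

\begin{theorem}\label{th:fun}
Assume that $\mu$ satisfies Condition (N), and consider the decision problem
$$\begin{cases}
H_0:&P\leq p\leq P+\theta\text{ on }\B(0,3R)\text{ for some convex
$L$-Lipschitz }P:\R^d\to\R,\\
H_1:&\mu\{|p-g|>4\eta\}\geq\eps/4\text{ for every convex }g:\R^d\to\R.
\end{cases}$$
Then Test A is one-sided, Test B has level at most $1/20$, and both have power at
least $19/20$.
\end{theorem}

\subsection{The case of sets}\label{sec:set}

Now $S\subset\R^d$ is an unknown Borel set, and we can observe $\ind_S$ at points
of our choice. We look for a point $o$ well inside $S$ and apply Theorem
\ref{th:fun} to a discrete version of the gauge of $S$ about $o$. Assume Condition
(N), and set
$$J=\Big\lceil\frac{16d}\eps\Big\rceil,\quad r=\frac1{12dJ^2},\quad
L=\frac{\sqrt d}r,\quad M=8LR,\quad\eta=\frac1{108\,dRJ^2}.$$
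With $\theta$ given by \eqref{eq:par}, let $K=\lceil M\log(M)/\theta\rceil$ and
$\delta=\log(M/2)/K$. Thus $\delta M\leq\theta\leq\eta$. For a given point $o$ we
define
\begin{equation}\label{eq:p}
\begin{gathered}
H_kx=o+e^{k\delta}(x-o),\qquad
k(x)=\#\{k\in\mathbb Z:\ |k|\leq K,\ H_kx\in S\}-K-1,\\
p(x)=e^{-\delta k(x)}.
\end{gathered}
\end{equation}
Then $0<p\leq M$, and one evaluation of $p$ costs $2K+1$ observations. The test
has three steps.

\begin{itemize}
\item[1.] Draw $3J$ points from $\mu$. For each such point $x$ and each $i\leq d$,
observe $x+kre_i$ for the integers $|k|\leq J$. Reject if, in one of these
strings, a point outside $S$ lies between two points of $S$. Call $x$ a
\emph{centre} if $x\in\Omega$ and $x\pm re_i\in S$ for all $i$. If there is no
centre, accept. Otherwise let $o$ be the first one.
\item[2.] Draw $3J$ new points from $\mu$. Reject if, for one of them, the
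sequence $(\ind_S(H_kx))_{|k|\leq K}$ fails to be non-increasing.
\item[3.] Apply Test A or Test B to the function $p$, and return its decision.
\end{itemize}

\begin{theorem}\label{th:set}
There is an absolute constant $C_2$ such that the following holds. Let $\mu$ be a
log-concave probability on $\R^d$, and let $\eps,\gamma\in(0,1/2)$. For a Borel
set $S\subset\R^d$, consider the decision problem
$$\begin{cases}
H_0:&S\text{ is convex},\\
H_1:&\mu(S\triangle C)\geq\eps\text{ for every convex set }C.
\end{cases}$$
Independent repetitions of the procedure above give
\begin{itemize}
\item[a)] a one-sided test with two rounds and power at least $1-\gamma$,
\item[b)] a test with one round, level at most $\gamma$ and power at least
$1-\gamma$,
\end{itemize}
each of which observes at most $(d/\eps)^{C_2}\log(1/\gamma)$ points.
\end{theorem}

\begin{remark}
For the Gaussian law and a small fixed $\eps$, it is proved in \cite{cdnsw} that a
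one-sided test needs $d^{c}$ observations for some $c>0$, with any number of
rounds. It is also proved there that a test with one round needs $d^{1/4-o(1)}$.
Hence Theorem \ref{th:set} settles both cases up to the value of the exponent. The
exponent given by our proof is in the hundreds, and we have not tried to optimize
it, so the test is not proposed for practical use in this form.
\end{remark}

The second round in a) cannot be removed.

\begin{proposition}\label{prop:lower}
Let $\mu$ be the standard Gaussian law and $\eps=1/250$. For large $d$, a
one-sided test with one round and power at least $1/2$ needs at least
$\frac12e^{\sqrt d/8}$ observations.
\end{proposition}

\subsection{The support of a uniform distribution}

In \cite{acf} and \cite{rv} there is no reference measure, and the data are drawn
from $S$ itself. If membership can also be observed, as in \cite{rv}, the sample
can be used to build a reference measure.

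\begin{corollary}\label{cor:support}
Let $S$ be a Borel set with $0<|S|<\infty$, and let $\eps\in(0,1)$. Assume that we
can draw uniform points from $S$ and observe $\ind_S$ at points of our choice.
There is a one-sided test of convexity with power at least $9/10$ whenever
$|S\triangle C|\geq\eps|S|$ for every convex set $C$. It uses
$\lceil80d^2/\eps\rceil$ draws and at most $(4d^d/\eps)^{C_3}$ observations, where
$C_3$ is an absolute constant.
\end{corollary}

\begin{remark}
In contrast with the bound $(cd/\eps)^d$ of \cite{rv}, the exponent of $1/\eps$
does not depend on $d$. If $S$ lies in a known convex body $W$ and
$|S|\geq v|W|$, then Theorem \ref{th:set} gives a bound polynomial in
$d/(\eps v)$. We do not know whether a bound polynomial in $d/\eps$ holds for
this relative error when no such body is available.
\end{remark}

\section{Appendix A}

This appendix contains the proof of Theorem \ref{th:main}. We begin with two
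lemmas, one on matchings and one on optimal transport. We then carry out a single
step of the deformation, and finally we iterate it.

The hypotheses of Theorem \ref{th:main} are in force throughout. They imply that
$f$, $\nabla f$ and $\nabla^2f$ are bounded on $\Omega$, and that $\lambda_f$ is
$\Lambda$-Lipschitz. Put
$$b=\int(\lambda_f-t)_+\,d\mu,\qquad G_0=\{x\in\Omega:\lambda_f(x)\leq2t\},$$
so that $\mu(\Omega\setminus G_0)\leq b/t$. For $x,y\in\Omega$ and $u\geq0$, let
\begin{align*}
E_u(x,y)&=f(y)-f(x)-\langle\nabla f(x),y-x\rangle+\frac u2\|y-x\|^2,\\
w(x,y)&=\int_0^1\big(\lambda_f((1-s)x+sy)-t\big)_+\,ds .
\end{align*}
Taylor's formula gives
\begin{equation}\label{eq:taylor}
E_u(x,y)\geq\|y-x\|^2\int_0^1(1-s)\big(u-\lambda_f((1-s)x+sy)\big)ds
\geq\|y-x\|^2\Big(\frac{u-t}2-w(x,y)\Big).
\end{equation}
We call a Borel set $G\subset\Omega$ \emph{$u$-compatible} if $E_u\geq0$ on
$G\times G$. A measure on $\Omega\times\Omega$ is a \emph{matching} if both of its
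marginals are at most $\mu$.

\subsection{Preliminary Lemmas}

\begin{lemma}\label{lem:cover}
Let $G\subset\Omega$ be Borel, and let $\Gamma\subset\Omega\times\Omega$ be open
and disjoint from the diagonal. There exist a matching $\pi$ carried by
$\Gamma\cap(G\times G)$ and a Borel set $U\subset G$ such that
$\mu(U)=2\pi(\Gamma)$ and no pair in $\Gamma$ has both points in $G\setminus U$.
\end{lemma}

\begin{proof}
Write $\Gamma=\bigcup_{i\geq1}A_i\times B_i$ with $A_i$ and $B_i$ open. Since
$\Gamma$ misses the diagonal, $A_i\cap B_i=\emptyset$. Let $U_0=\emptyset$. Given
$U_{i-1}$, consider the sets $(A_i\cap G)\setminus U_{i-1}$ and
$(B_i\cap G)\setminus U_{i-1}$, and let $m_i$ be the smaller of their measures. As
$\mu$ has no atoms, they have Borel subsets $A_i'$ and $B_i'$ of measure $m_i$, at
least one of which is the whole set. Put $U_i=U_{i-1}\cup A_i'\cup B_i'$, and
define
$$U=\bigcup_iU_i,\qquad
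\pi=\sum_{i:\,m_i>0}\frac1{m_i}\,\mu|_{A_i'}\otimes\mu|_{B_i'}.$$
All the sets $A_i'$, $B_i'$ are pairwise disjoint, so $\pi$ is a matching and
$\mu(U)=2\pi(\Gamma)$. For every $i$, the set $U$ contains $A_i\cap G$ or
$B_i\cap G$.
\end{proof}

We shall use three standard facts, in which $\nabla^2\varphi$ is the almost
everywhere defined Hessian of a convex function $\varphi:\R^d\to\R$. Let $q$ and
$\rho_1$ be non-negative functions with bounded supports and the same finite
positive integral. We identify them with the measures that they define.
\begin{itemize}
\item[(T1)] There is a convex $\varphi$ such that $\nabla\varphi$ maps $q$ to
$\rho_1$, and the coupling $(z,\nabla\varphi(z))$ maximizes the integral of
$\langle z,y\rangle$ among all couplings of $q$ and $\rho_1$ (see \cite{bre}).
\item[(T2)] If $\varphi$ is convex and $\nabla\varphi$ maps $q$ to $\rho_1$, then
$q=\rho_1(\nabla\varphi)\det\nabla^2\varphi$ holds $q$-almost everywhere (see
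\cite[Section 4]{mcc}).
\item[(T3)] If $\varphi$ is convex and $\psi\geq0$ is Borel, then
$\int\psi(\nabla\varphi)\det\nabla^2\varphi\,dz\leq\int\psi\,dy$. This follows
from the fact that $\det\nabla^2\varphi$ is the density of the absolutely
continuous part of the measure $A\mapsto|\partial\varphi(A)|$ (see
\cite[Section 4]{mcc}).
\end{itemize}

\begin{lemma}\label{lem:transport}
Let $u\geq8t$, let $G\subset G_0$ be $u$-compatible, and let $\pi$ be a matching
carried by $G\times G$. There is a matching $\pi'$ with the same marginals as
$\pi$ such that
$$\int E_u\,d\pi'\leq\int E_u\,d\pi\qquad\text{and}\qquad\int w\,d\pi'\leq b.$$
\end{lemma}

\begin{proof}
We may assume that $\pi\neq0$. Let $\rho_0,\rho_1\leq\rho$ be the densities of its
marginals, and put $F=f+u\|\cdot\|^2/2$. Since $\nabla^2F$ is positive definite on
$G_0$, the map $\nabla F$ is a diffeomorphism in a neighbourhood of each point of
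$G$. Hence the image of $\rho_0$ under $\nabla F$ has a density $q$, whose support
is bounded.

The function
$$\varphi_0(z)=\sup_{y\in G}\big(\langle z,y\rangle-F(y)\big)$$
is convex and finite on $\R^d$. If $x\in G$ and $z=\nabla F(x)$, compatibility
says that the supremum is attained at $y=x$, so $x$ is a subgradient of
$\varphi_0$ at $z$. As $\varphi_0$ is differentiable $q$-almost everywhere,
$\nabla\varphi_0(\nabla F(x))=x$ for $\rho_0$-almost every $x$. Therefore
$\nabla\varphi_0$ maps $q$ to $\rho_0$, and $\nabla F(\nabla\varphi_0(z))=z$ for
$q$-almost every $z$.

Let $\varphi_1$ be given by (T1) for $q$ and $\rho_1$, and let $\pi'$ be the image
of $q$ under $(\nabla\varphi_0,\nabla\varphi_1)$. It has the same marginals as
$\pi$. In the expression
$$E_u(x,y)=F(y)-F(x)+\langle\nabla F(x),x\rangle-\langle\nabla F(x),y\rangle,$$
the integrals of the first three terms depend only on the marginals. The image of
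$\pi$ under $(x,y)\mapsto(\nabla F(x),y)$ is a coupling of $q$ and $\rho_1$, and
the image of $\pi'$ is the optimal one. This proves the first inequality.

For $0<s<1$ let $\varphi_s=(1-s)\varphi_0+s\varphi_1$. The density $\rho$ is
log-concave, and so is the determinant on positive semidefinite matrices. By (T2)
we have, $q$-almost everywhere,
$$\rho(\nabla\varphi_s)\det\nabla^2\varphi_s\geq
\big(\rho_0(\nabla\varphi_0)\det\nabla^2\varphi_0\big)^{1-s}
\big(\rho_1(\nabla\varphi_1)\det\nabla^2\varphi_1\big)^{s}=q.$$
Let $\psi=(\lambda_f-t)_+$ on $\Omega$ and $\psi=0$ elsewhere. Then (T3) gives
$$\int\psi\big((1-s)x+sy\big)\,d\pi'=\int\psi(\nabla\varphi_s)\,q\,dz
\leq\int(\psi\rho)(\nabla\varphi_s)\det\nabla^2\varphi_s\,dz\leq
\int\psi\,d\mu=b .$$
Integrating over $s$ yields the second inequality.
\end{proof}

\subsection{One step of the deformation}

Let $a=1/(11000\,d)$. The essential feature of the next result is that its bound
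does not involve $\mu(\Omega\setminus G)$.

\begin{proposition}\label{prop:step}
Let $u'=(1-a)u\geq8t$. Every $u$-compatible set $G\subset G_0$ contains a
$u'$-compatible set $G'$ such that
$$\mu(G\setminus G')\leq2304\,\log\Big(2+\frac{\Lambda D}t\Big)\,\frac bu .$$
\end{proposition}

\begin{proof}
For $\ell>0$ consider the open set
$$\Gamma_\ell=\big\{(x,y)\in\Omega\times\Omega:\ E_{u'}(x,y)<0,\
\ell<\|y-x\|<3\ell\big\}.$$
Let $\pi$ be a matching carried by $\Gamma_\ell\cap(G\times G)$, with total mass
$m$. We claim that
\begin{equation}\label{eq:mass}
m\leq384\,b/u .
\end{equation}

For $\xi\in\R^d$ and $\beta\in\R$, put
$$\Phi(x,y)=\cos(\langle\xi,y\rangle+\beta)-\cos(\langle\xi,x\rangle+\beta).$$
Apply Lemma \ref{lem:transport} to the restriction of $\pi$ to $\{\Phi>0\}$, and
let $\pi'$ be the resulting matching. Its mass is at most $m$. The integral of
$\Phi$ depends only on the marginals, so
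\begin{equation}\label{eq:same}
\int\Phi_+\,d\pi=\int\Phi\,d\pi'.
\end{equation}
On $\Gamma_\ell$ we have $E_u=E_{u'}+au\|y-x\|^2/2\leq9au\ell^2/2$. Hence
$\int E_u\,d\pi'\leq9au\ell^2m/2$.

Let $V=\{w\leq u/8\}$. Markov's inequality gives $\pi'(V^c)\leq8b/u$. On $V$ we
have $E_u\geq u\|y-x\|^2/4$, by \eqref{eq:taylor} and $t\leq u/8$. Moreover $\pi'$
is carried by $G\times G$, where $E_u\geq0$. It follows that
$$\int_V\|y-x\|^2\,d\pi'\leq\frac4u\int E_u\,d\pi'\leq18\,a\ell^2m .$$
In \eqref{eq:same} we bound $\Phi$ by $2$ on $V^c$ and by $\|\xi\|\,\|y-x\|$ on
$V$. The Cauchy--Schwarz inequality then gives, for all $\xi$ and $\beta$,
\begin{equation}\label{eq:upper}
\int\Phi_+\,d\pi\leq\frac{16\,b}u+\sqrt{18a}\;\ell\,\|\xi\|\,m .
\end{equation}

Now let $\xi$ be Gaussian with mean zero and covariance $\ell^{-2}I$, and let
$\beta$ be independent of $\xi$ and uniform on $[0,2\pi]$. For
$(x,y)\in\Gamma_\ell$,
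$$\E\,\Phi(x,y)^2=1-\E\cos\langle\xi,y-x\rangle
=1-e^{-\|y-x\|^2/(2\ell^2)}\geq1-e^{-1/2}>\frac13 .$$
Since $|\Phi|\leq2$ and $\Phi(x,y)$ has a symmetric law,
$\E\,\Phi_+(x,y)\geq1/12$. Also $\ell\,\E\|\xi\|\leq\sqrt d$ and
$\sqrt{18ad}\leq1/24$. Taking expectations in \eqref{eq:upper} we obtain
$m/12\leq16b/u+m/24$, which is \eqref{eq:mass}.

By Lemma \ref{lem:cover} and \eqref{eq:mass}, there is a set $U_\ell$ with
$\mu(U_\ell)\leq768\,b/u$ such that no pair in $\Gamma_\ell$ has both points in
$G\setminus U_\ell$.

If $x\in G_0$ and $\|y-x\|\leq t/\Lambda$, then $\lambda_f\leq3t<u'$ on the
segment $[x,y]$, and so $E_{u'}(x,y)\geq0$ by \eqref{eq:taylor}. Thus every pair
in $G\times G$ with $E_{u'}<0$ belongs to $\Gamma_\ell$ for some
$\ell=2^jt/\Lambda<D$, where $j\geq0$ is an integer. There are at most
$3\log(2+\Lambda D/t)$ such values of $\ell$. We obtain $G'$ by removing the
corresponding sets $U_\ell$ from $G$.
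\end{proof}

\subsection*{Proof of Theorem \ref{th:main}}

Let $u_k=8t(1-a)^{-k}$, and choose $N$ such that $u_N\geq\sup_\Omega\lambda_f$. By
\eqref{eq:taylor}, $G_0$ is $u_N$-compatible. We apply Proposition \ref{prop:step}
with $u=u_N,u_{N-1},\dots,u_1$ in turn, and arrive at an $8t$-compatible set $G$.
Since $\sum_{k\geq1}1/u_k\leq1/(8ta)$,
$$\mu(\Omega\setminus G)\leq\frac bt+
\frac{288}{a}\log\Big(2+\frac{\Lambda D}t\Big)\frac bt
\leq C_1\frac dt\log\Big(2+\frac{\Lambda D}t\Big)\,b,$$
with $C_1=4\cdot10^6$. If $G$ is empty, any convex $g$ will do. Otherwise let
$F=f+4t\|\cdot\|^2$ and
$$g(y)=\sup_{x\in G}\big(F(x)+\langle\nabla F(x),y-x\rangle\big).$$
This function is convex and finite on $\R^d$. Compatibility gives $g\leq F$ on
$G$, and the choice $x=y$ gives $g\geq F$ on $G$. \qed

\section{Appendix B}

\subsection{Proof of Theorem \ref{th:fun}}

The kernel $\kappa$ is of class $\mathcal C^3$, and for $|\alpha|\leq3$,
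$$\partial^\alpha f(x)=(-\sigma)^{-|\alpha|}\int p(x+\sigma z)\,
\partial^\alpha\kappa(z)\,dz .$$
In particular $\hat A(x)$ is an unbiased estimator of $\nabla^2f(x)$. Bounding the
operator norm by the Frobenius norm, we get
\begin{equation}\label{eq:smooth}
\begin{gathered}
\|\nabla^2f(x)\|\leq\Lambda,\qquad
\|\nabla^2f(x)-\nabla^2f(y)\|\leq\Lambda\|x-y\|,\\
\E\|\hat A(x)-\nabla^2f(x)\|^2\leq\Lambda^2/n .
\end{gathered}
\end{equation}
By \eqref{eq:par} we have $nh^2\geq80T$, and hence
\begin{equation}\label{eq:cheb}
\pr\big(\|\hat A(x)-\nabla^2f(x)\|>t/8\big)\leq\frac4{nh^2}\leq\frac1{20T}.
\end{equation}

\medskip\noindent\emph{The level.} Assume $H_0$. All the evaluations are made in
$\B(0,3R)$. Since $P$ is $L$-Lipschitz,
$|p(x+\sigma Z_j)-p(x)|\leq\eta+\theta\leq2\eta$, so (E1) cannot occur. Since $P$
is convex,
$$p(y_j+he)+p(y_j-he)-2p(y_j)\geq P(y_j+he)+P(y_j-he)-2P(y_j)-2\theta
\geq-2\theta,$$
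so (E2) cannot occur either. Thus Test A is one-sided.

On $\Omega$, the function $f$ is the sum of the smoothing of $P$, which is convex,
and the smoothing of a function with values in $[0,\theta]$. The Hessian of the
latter has norm at most $\Lambda\theta/M\leq\Lambda h=t/4$. Therefore (E3) requires
$\|\hat A(x)-\nabla^2f(x)\|>t/4$. By \eqref{eq:cheb}, Test B has level at most
$1/20$.

\medskip\noindent\emph{The power.} Assume $H_1$, and let
$$B_1=\{x\in\Omega:|f(x)-p(x)|>3\eta\},\qquad
B_2=\{x\in\Omega:\lambda_f(x)>t\}.$$
We first show that $\mu(B_1\cup B_2)\geq\tau$. If not, then
$\int_\Omega(\lambda_f-t)_+d\mu\leq\Lambda\tau$. Apply Theorem \ref{th:main} to
$\mu$ conditioned on $\Omega$, which is log-concave, and multiply \eqref{eq:main}
by $\mu(\Omega)$. By the choice of $\tau$, there is a convex $g$ which equals
$f+4t\|\cdot\|^2$ on $\Omega$, except on a set of $\mu$-measure at most $\eps/10$.
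As $4t\|x\|^2\leq\eta$ on $\Omega$ and $\tau\leq\eps/10$,
$$\mu\{|p-g|>4\eta\}\leq\mu(\Omega^c)+\frac\eps{10}+\mu(B_1)<\frac\eps4,$$
which contradicts $H_1$.

Next we show that a trial with $x\in B_1\cup B_2$ leads to rejection with
probability at least $1/2$, in either test. Let $x\in B_1$. The variable
$|p(x+\sigma Z)-p(x)|$ is at most $M$ and has mean greater than $3\eta$, so it
exceeds $2\eta$ with probability at least $\eta/M$. Hence (E1) has probability at
least $1-e^{-10}$.

Let $x\in B_2$. With probability at least $19/20$ we have
$\|\hat A(x)-\nabla^2f(x)\|\leq t/8$. In that case (E3) occurs, and
$\langle\nabla^2f(x)e,e\rangle\leq-3t/4$. By \eqref{eq:smooth}, the second
derivative of $f$ in the direction $e$ is then at most $-t/2$ on the segment
$[x-he,x+he]$, so that
$$f(x+he)+f(x-he)-2f(x)\leq-th^2/2=-4\theta .$$
Given $x$ and $e$, the second differences in (E2) are iid, and the left-hand side
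is their mean. They are bounded below by $-2M$. Each of them is therefore smaller
than $-2\theta$ with probability at least $\theta/M$, and (E2) has conditional
probability at least $1-e^{-10}$.

Consequently, each test accepts with probability at most
$(1-\tau/2)^T\leq e^{-3}<1/20$. \qed

\subsection{Proof of Theorem \ref{th:set}}

The problem is invariant under affine maps, so we may assume Condition (N). We
need two lemmas. The first says that $\mu$ is almost invariant under small
translations and homotheties. The second bounds the measure of a boundary layer of
an arbitrary set by a quantity that the test controls. For an affine bijection $H$
we put $\Delta(H)=\sup_A|\mu(HA)-\mu(A)|$, where $A$ ranges over the Borel sets.
Clearly $\Delta(H^{-1})=\Delta(H)$ and $\Delta(HH')\leq\Delta(H)+\Delta(H')$.

\begin{lemma}\label{lem:inv}
The translation by a vector $y$ has $\Delta\leq12d\|y\|$. A homothety with centre
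in $\Omega$ and ratio $e^{s}$ has $\Delta\leq18dR|s|$.
\end{lemma}

\begin{proof}
Let $Hx=(1-s)x+sv$ with $0<s<1$ and $\|v\|\leq1$. Condition (N) gives
$\rho(Hx)\geq\rho(x)^{1-s}\rho(v)^s\geq e^{-5ds}\rho(x)$. Hence
$$\mu(HA)\geq(1-s)^de^{-5ds}\mu(A)\geq\mu(A)-6ds .$$
Applying this also to $A^c$, we get $\Delta(H)\leq6ds$. The translation by $sv$ is
the composition of $H$ with the inverse of $x\mapsto(1-s)x$. This proves the first
claim for $\|y\|<1$, and it is trivial otherwise. For $s>0$, the homothety with
centre $o$ and ratio $e^{-s}$ is $x\mapsto e^{-s}x$ followed by the translation by
$(1-e^{-s})o$. Both it and its inverse have $\Delta\leq6ds+12dRs\leq18dRs$.
\end{proof}

\begin{lemma}\label{lem:string}
Let $\Delta(H)\leq J^{-2}$, and let $B$ be a Borel set. Suppose that, for $x$
outside a set of measure at most $1/J$, the set $\{0\leq k\leq J:H^kx\in B\}$ is
empty or consists of consecutive integers. Then
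$\mu\{x\in B:Hx\notin B\}\leq3/J$.
\end{lemma}

\begin{proof}
Let $A=\{x\in B:Hx\notin B\}$. The sum $\sum_{k=0}^{J-1}\ind_A(H^kx)$ is at most
$1$ outside the exceptional set and at most $J$ everywhere, so its integral is at
most $2$. Each of its terms has integral at least $\mu(A)-1/J$. Thus
$J\mu(A)-1\leq2$.
\end{proof}

\noindent\emph{The level.} Let $S$ be convex. Step 1 cannot reject. If it finds a
centre $o$, then $S$ contains the convex hull of the points $o\pm re_i$, and
therefore the ball $\B(o,1/L)$. In particular Step 2 cannot reject. The gauge
$$\chi(x)=\inf\{s>0:\ o+(x-o)/s\in S\}$$
is convex and $L$-Lipschitz, and so is $P=\max(\chi,2/M)$. The point $H_kx$
belongs to $S$ if $e^{k\delta}\chi(x)<1$, and does not if $e^{k\delta}\chi(x)>1$.

Let $\|x\|\leq3R$. Then $\chi(x)<4LR=M/2=e^{K\delta}$. So $k(x)\geq-K$, and $k(x)$
is the largest $k\leq K$ with $H_kx\in S$. This gives $p(x)\geq P(x)$. If
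$k(x)=K$, then $p(x)=2/M\leq P(x)$. If $k(x)<K$, then $H_{k(x)+1}x\notin S$, so
$p(x)\leq e^\delta\chi(x)$. In both cases
$$0\leq p(x)-P(x)\leq(e^\delta-1)M/2\leq\delta M\leq\theta .$$
Thus $p$ satisfies the null hypothesis of Theorem \ref{th:fun}. The procedure is
one-sided with Test A, and has level at most $1/20$ with Test B.

\medskip\noindent\emph{The power.} Assume $H_1$. Taking $C$ to be a single point,
we see that $\mu(S)\geq\eps$.

We claim that a point drawn in Step 1 causes a rejection or is a centre, with
probability at least $1/J$. Indeed, suppose that it causes a rejection with
probability less than $1/J$. By Lemma \ref{lem:inv}, we can apply Lemma
\ref{lem:string} to $B=S$ and to each of the $2d$ translations by $\pm re_i$. The
point is then a centre with probability at least
$$\mu(S)-\frac{6d}J-\mu(\Omega^c)\geq\eps-\frac{3\eps}8-\frac\eps{100}
\geq\frac1J .$$
Hence Step 1 accepts with probability at most $e^{-3}$.

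Now fix any $o\in\Omega$. Let $B_0$ be the set of points $x$ for which
$(\ind_S(H_kx))_{|k|\leq K}$ fails to be non-increasing. If $\mu(B_0)>1/J$, then
Step 2 rejects with probability at least $1-e^{-3}$. Suppose that
$\mu(B_0)\leq1/J$. We shall prove that $p$ satisfies the alternative hypothesis of
Theorem \ref{th:fun}.

Assume on the contrary that $\mu\{|p-g|>4\eta\}<\eps/4$ for some convex $g$, and
consider the convex set $C=\{g\leq1\}$. Let $m=\lfloor5\eta/\delta\rfloor+1$. Then
$5\eta<m\delta\leq6\eta$, and $Jm\leq K$ because $6J\eta\leq1\leq K\delta$.

Take $x\in S\triangle C$ with $x\notin B_0$ and $|p(x)-g(x)|\leq4\eta$. For
$|k|\leq K$, we have $H_kx\in S$ if and only if $k\leq k(x)$. In particular,
$x\in S$ if and only if $p(x)\leq1$. Thus $1$ lies between $p(x)$ and $g(x)$, and
$|p(x)-1|\leq4\eta$. As $\eta\leq1/20$, this gives $|\log p(x)|\leq5\eta$, and so
$|k(x)|<m$. Consequently $x$ belongs to one of the two sets
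$$\{y\in S:H_my\notin S\},\qquad\{y\notin S:H_{-m}y\in S\}.$$
By Lemma \ref{lem:inv}, $\Delta(H_{\pm m})\leq108\,dR\eta=J^{-2}$. Lemma
\ref{lem:string}, applied to $(H_m,S)$ and to $(H_{-m},S^c)$ with the exceptional
set $B_0$, shows that each of the two sets has measure at most $3/J$. Therefore
$$\mu(S\triangle C)\leq\frac\eps4+\frac1J+\frac6J\leq
\frac\eps4+\frac{7\eps}{16}<\eps,$$
which contradicts $H_1$. So Step 3 rejects with probability at least $19/20$.
Altogether, the procedure has power at least $9/10$.

\medskip\noindent\emph{Rounds and size.} Given $o$, the points observed in
\eqref{eq:p} do not depend on $S$. For each of the $3J$ points of Step 1, we can
therefore make in the first round the observations that would be needed if it were
chosen as $o$. We use independent draws for them, and we keep only those that
belong to the first centre. The only exception is formed by the evaluations in
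(E2), which make up the second round of Test A.

The number of observations is $\mathcal O(dJ^2+JK(J+nT))$, which is bounded by a
fixed power of $d/\eps$. Finally, we run $\mathcal O(\log(1/\gamma))$ independent
copies in parallel. For a) we reject if some copy rejects. For b) we follow the
majority and apply Hoeffding's inequality. \qed

\subsection{Proof of Proposition \ref{prop:lower}}

For a unit vector $e$, let
$$Q(x)=\|x\|^2-(1+\sqrt d)\langle e,x\rangle^2,\qquad S_e=\{Q\leq d\}.$$
Write $x=y+se$ with $y\perp e$, and put $W=(\|y\|^2-d)/\sqrt d$. Then $x\in S_e$
if and only if $s^2\geq W$. If $1\leq W\leq4$, the section of $S_e$ by the line
$y+\R e$ contains $\{|s|\geq2\}$ and misses $\{|s|<1\}$. It thus differs from every
interval by a set of Gaussian measure at least $0.022$. As $d\to\infty$, $W$
converges in law to $N(0,2)$, and $\pr(1\leq W\leq4)$ tends to a limit greater than
$0.23$. Hence $S_e$ satisfies $H_1$ for large $d$.

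Let $x_1,\dots,x_N$ be the design, and let $e$ be uniform on the sphere and
independent of it. For a fixed $v\neq0$, the usual bound for spherical caps gives
$$\pr(Q(v)<0)\leq2\exp\Big(-\frac{d}{2(1+\sqrt d)}\Big)\leq2e^{-\sqrt d/4}.$$
So with probability at least $1-N^2e^{-\sqrt d/4}$ we have, for all $i$ and $j$,
$$Q(x_j)-Q(x_i)-\langle\nabla Q(x_i),x_j-x_i\rangle=Q(x_j-x_i)\geq0 .$$
In that case the maximum $g$ of the tangent planes to $Q$ at the design points
agrees with $Q$ on the design. The observations are the same as for the convex set
$\{g\leq d\}$, and a one-sided test must accept. Therefore
$N^2e^{-\sqrt d/4}\geq1/2$. \qed

\subsection{Proof of Corollary \ref{cor:support}}

Draw a uniform sample $\aleph_n$ from $S$, with $n=\lceil80d^2/\eps\rceil$. Almost
surely its convex hull has interior points, and we accept if it does not. Let $W$
be the ellipsoid of least volume containing $\aleph_n$. By John's theorem
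\cite{john}, $|W|\leq d^d|\mathcal H(\aleph_n)|$, and the minimal ellipsoid of a
finite set is determined by at most $d(d+3)/2\leq2d^2$ of its points.

Among $n+1$ points, at most $2d^2$ can therefore lie outside the minimal ellipsoid
of the others. By exchangeability, $\E|S\setminus W|\leq2d^2|S|/(n+1)$. Hence
$|S\setminus W|\leq\eps|S|/2$ with probability at least $19/20$.

Observe five uniform points of $\mathcal H(\aleph_n)$, and reject if one of them
is not in $S$. Otherwise apply Theorem \ref{th:set} a), with $\mu$ uniform on $W$,
with $\gamma=1/20$, and with $\eps/(4d^d)$ in place of $\eps$. This test is
one-sided and has the stated size.

Assume the alternative hypothesis and $|S\setminus W|\leq\eps|S|/2$. If
$|S|<|\mathcal H(\aleph_n)|/2$, the five points lead to rejection with probability
at least $31/32$. If not, then $|W|\leq2d^d|S|$, and every convex set $C$
satisfies
$$|(S\triangle C)\cap W|=|S\triangle(C\cap W)|-|S\setminus W|\geq
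\frac{\eps|S|}2\geq\frac{\eps|W|}{4d^d}.$$
Theorem \ref{th:set} then gives rejection with probability at least $19/20$. The
power is thus at least $9/10$. \qed

\end{document}
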